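\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\F}{\mathbb{F}}
\newenvironment{pf}{\noindent{\sl Proof.}}{\hfill$\square$\medskip}
\title{Countable groups with uncountable automorphism towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent We construct a countable, residually finite, centreless group whose automorphism tower has uncountable height. In fact the height exceeds the rank of every projective well-founded relation. The group is built from finite maps which admit neither dualities nor trialities.
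\end{abstract}

\section{Introduction}

In~\cite{Wie}, Wielandt proved that the automorphism tower of a finite centreless group stops after finitely many steps. A centreless group $G$ embeds in $\Aut G$, which is again centreless, so one can define
\[G_0=G,\qquad G_{\alpha+1}=\Aut G_\alpha,\qquad G_\lambda=\bigcup_{\alpha<\lambda}G_\alpha\quad\hbox{for limit ordinals $\lambda$}.\]
The {\sl height\/} $\tau(G)$ of this tower is the least $\alpha$ with $G_{\alpha+1}=G_\alpha$. Thomas~\cite{Tho85,Tho98} showed that if $G$ has infinite cardinality $\kappa$ then $\tau(G)<(2^\kappa)^+$, and that every ordinal below $\kappa^+$ occurs as such a height. Let $\tau_\kappa$ be the least ordinal exceeding all the heights for cardinality $\kappa$.

For uncountable $\kappa$, Just, Shelah and Thomas~\cite{JST} used forcing to show that $\tau_\kappa$ can exceed $2^\kappa$, and Shelah~\cite{She} proved in ZFC that it does so for certain singular cardinals. These results leave out the countable case, where the basic question is whether there is a countable centreless group $G$ with $\tau(G)\geq\omega_1$. Kaplan and Shelah~\cite{KS09}, who obtained an upper bound for $\tau_{\aleph_0}$ from descriptive set theory, record this as open, and Hamkins~\cite{Ham} asks it without the condition on the centre. Paolini and Rabideau~\cite{PR} have recently shown how varied the first step of the tower of a countable group can be, but we know of no earlier example with uncountably many steps.

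We shall answer the question affirmatively, in ZFC. Theorem~6.2 gives a countable centreless group $G$, which is also residually finite, such that $\tau(G)$ exceeds the rank of every projective well-founded relation. Thus $\tau(G)$ is greater than $\omega_1$, and indeed than all the projective ordinals $\boldsymbol\delta^1_n$. It follows that $\tau_{\aleph_0}>2^{\aleph_0}$ is consistent, even with a large continuum. A simpler argument (Theorem~4.2) shows that $\tau_\kappa>\kappa^+$ for every infinite $\kappa$.

Our way of controlling automorphisms comes from Jones and Poulton~\cite{JP}. They wanted maps invariant under some, but not all, of Wilson's operations~\cite{Wil}, that is, of the outer automorphisms of the group $\Gamma=V_4*C_2$. They obtained them as parallel products of maps which admit no operations and have almost simple groups. The simple factors remain visible in the product, so they prevent unwanted symmetries from appearing. We apply this idea to infinitely many maps at once, and to every stage of a transfinite tower. This reduces the problem to one about iterated normalisers in products of finite groups of odd order, which can be handled by linear algebra. The use of iterated normalisers to compute automorphism towers is due to Thomas, and their connection with ranks of well-founded relations is exploited in~\cite{She}.

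\section{Towers and maps}

If $H$ is a subgroup of a group $P$, its {\sl normaliser tower\/} is defined by $N_0=H$ and $N_{\alpha+1}=N_P(N_\alpha)$, with unions at limit ordinals. Its height $\nu(H,P)$ is the least $\alpha$ with $N_{\alpha+1}=N_\alpha$. The tower of $H\times H'$ in $P\times P'$ is, stage by stage, the direct product of the towers of $H$ and $H'$.

The {\sl reduced product\/} of a countably infinite family of groups or rings $P_n$ is
\[P=\prod_nP_n\Big/\bigoplus_nP_n.\]
A homomorphism or an action is {\sl coordinatewise\/} if it is induced by homomorphisms or actions of the individual factors. We call $P$ an {\sl odd product\/} if each $P_n$ is a finite group of odd order. An odd product contains no involutions. If one odd product acts coordinatewise on another, their semidirect product is again an odd product.

Now let
\[\Gamma=\langle R_0,R_1,R_2\mid R_0^2=R_1^2=R_2^2=(R_0R_2)^2=1\rangle=V*\langle R_1\rangle,\]
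where $V=\langle R_0,R_2\rangle$ is a Klein four-group. A finite map $\mathcal M$, possibly with boundary, amounts to a transitive action of $\Gamma$ on a finite set $\Omega$ of {\sl blades\/}~\cite{BS}, and we can take this as the definition. All our actions are on the left. The group $\Aut\mathcal M$ is the centraliser of $\Gamma$ in $\Sym\Omega$.

The group $\Gamma$ is centreless. Jones and Thornton~\cite{JT} showed that $\Aut\Gamma$ is the semidirect product of its group of inner automorphisms by the group $\Sigma=\Aut V\cong S_3$ of {\sl operations}, which fix $R_1$. A permutation $g$ of $\Omega$ {\sl induces\/} $\sigma\in\Sigma$ if $g\gamma g^{-1}$ acts as $\sigma(\gamma)$ for all $\gamma\in\Gamma$. If such a permutation exists, $\mathcal M$ {\sl admits\/} $\sigma$.

Cori and Mach\`\i~\cite{CM} showed that every finite group is the automorphism group of a map. We need the following variant.

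\begin{lemma}
Let $P$ be a finite group, and let $\Phi$ be a finite subset of $\Gamma\setminus\{1\}$. There are arbitrarily large finite maps $\mathcal M$ such that $\Aut\mathcal M\cong P$, $\mathcal M$ admits no non-identity operation, and no element of $\Phi$ fixes every blade.
\end{lemma}

\begin{pf}
Choose a finite connected simple cubic graph $\Theta_0$ with cycle rank at least $|P|$ and with at least $|\Phi|$ edges. It has a connected regular covering $\Theta$ with covering group $P$. Subdivide the edges of $\Theta_0$ into long paths of mutually distinct lengths, and subdivide $\Theta$ correspondingly. A trivalent vertex of $\Theta_0$ is determined by the lengths of the three paths meeting there. Every automorphism of $\Theta$ therefore commutes with the projection to $\Theta_0$, so $\Aut\Theta=P$.

Label each half-edge of $\Theta_0$ with an element of $V$, using distinct labels at each vertex, and lift the labels to $\Theta$. The blades of $\mathcal M$ are the pairs $(y,v)$, where $y$ is a vertex of $\Theta$ and $v\in V$. The group $V$ acts by multiplication on the second entry. The generator $R_1$ transposes $(y,v)$ and $(y',v')$ whenever an edge $yy'$ has labels $v$ at $y$ and $v'$ at $y'$, and it fixes all other blades. This action of $\Gamma$ is transitive, and it commutes with the faithful action of $P$ on the first entry.

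Suppose that $g$ induces $\sigma$. Then $g$ permutes the orbits of $V$ and commutes with $R_1$, so it induces an automorphism of $\Theta$. After multiplying $g$ by an element of $P$ we may assume that this automorphism is trivial. Then $g$ fixes every blade corresponding to a half-edge. In particular it fixes three blades $(y,v_1),(y,v_2),(y,v_3)$ at a trivalent vertex, so $\sigma$ fixes $v_1v_2$ and $v_1v_3$, giving $\sigma=1$. Now $g$ centralises a transitive group and fixes a blade, so $g=1$. This proves the first two assertions.

We obtain the third by choosing the labels. Each element of $\Phi$ is conjugate to $R_1$, to a non-identity element of $V$, or to a word $w=v_kR_1\cdots v_1R_1$ with $k\geq1$ and each $v_i\in V\setminus\{1\}$. Elements of the first two kinds move some blade. For each such word $w$, reserve one of the paths in $\Theta_0$, choose consecutive interior vertices $y_0,\ldots,y_k$ on it, and let the two labels at $y_i$ have product $v_i$ for $i=1,\ldots,k$. Then $w$ sends a blade lying over $y_0$ to one lying over $y_k$.
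\end{pf}

\section{Towers from parallel products}

The monodromy group of a parallel product of maps is the image of $\Gamma$ in the product of the symmetric groups on their sets of blades. We enlarge this group so that, as in~\cite[\S5]{JP}, the factors can be recognised from its simple sections. Groups lying between the direct sum and the Cartesian product of a sequence of alternating groups go back to Neumann~\cite{Neu}, and the following property of such groups is standard.

\begin{lemma}
Let the sets $\Omega_n$ have distinct finite cardinalities, all at least $7$. Put $\Pi=\prod_n\Sym\Omega_n$ and $D=\bigoplus_n\Sym\Omega_n$, and let $D\leq G\leq\Pi$. Then $G$ is centreless, and its automorphism tower is its normaliser tower in $\Pi$.
\end{lemma}

\begin{pf}
The subgroup $D'=\bigoplus_n\Alt\Omega_n$ has trivial centraliser in $\Pi$, so $G$ is centreless and $N_\Pi(G)$ embeds in $\Aut G$. A non-trivial normal subgroup of $G$ fails to centralise some $\Alt\Omega_n$, and hence contains it. Thus the groups $\Alt\Omega_n$ are the minimal normal subgroups of $G$. They have distinct orders, so each is characteristic.

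An automorphism $\phi$ of $G$ therefore acts on $\Alt\Omega_n$ as conjugation by some $g_n\in\Sym\Omega_n$. Let $g=(g_n)$. For each $h\in G$ the elements $\phi(h)$ and $ghg^{-1}$ act in the same way on $D'$, so they are equal. Thus $\Aut G=N_\Pi(G)$, with $G$ corresponding to the inner automorphisms. Every stage of the normaliser tower lies between $D$ and $\Pi$, so the result follows by transfinite induction.
\end{pf}

\begin{thm}
If $H$ is a countable subgroup of an odd product $P$, then there is a countable, residually finite, centreless group $G$ with $\tau(G)=\nu(H,P)$.
\end{thm}

\begin{pf}
Let $P$ be the reduced product of $P_1,P_2,\ldots$, and enumerate $\Gamma\setminus\{1\}$ as $w_1,w_2,\ldots$. Apply Lemma~2.1 to $P_n$ and $\{w_1,\ldots,w_n\}$ to obtain maps $\mathcal M_n$ whose sets of blades satisfy $7\leq|\Omega_1|<|\Omega_2|<\cdots$. With $\Pi$ and $D$ as in Lemma~3.1, both $\Gamma$ and $P$ embed in $\Pi/D$. They commute, and $\Gamma$ is centreless, so they generate $\Gamma\times P$. We claim that
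\begin{equation}
N_{\Pi/D}(\Gamma\times N)=\Gamma\times N_P(N)\quad\hbox{for every $N\leq P$}.
\end{equation}

The right side is clearly contained in the left. Conversely, let $g$ normalise $\Gamma\times N$. Since $N$ has no involutions, $\Gamma$ is the subgroup generated by the involutions of $\Gamma\times N$, so $g$ normalises $\Gamma$. After multiplying $g$ by an element of $\Gamma$, we may assume that it acts on $\Gamma$ as some $\sigma\in\Sigma$. The three equations $gR_ig^{-1}=\sigma(R_i)$ hold in all but finitely many coordinates, so $g_n$ induces $\sigma$ on $\mathcal M_n$ for all large $n$. Hence $\sigma=1$, and $g_n\in P_n$ for all large $n$. Thus $g\in P$, and~(1) follows.

Let $G$ be the inverse image of $\Gamma\times H$ in $\Pi$. It is countable, and it is residually finite since $\Pi$ is. By Lemma~3.1 and~(1), $G$ is centreless and $G_\alpha/D=\Gamma\times N_\alpha$ for all $\alpha$, where $(N_\alpha)$ is the normaliser tower of $H$ in $P$.
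\end{pf}

\section{Towers in semidirect products}

All the normaliser towers we need can be computed from the following observation.

\begin{lemma}
Let $P$ act on an abelian group $Y$, written additively, and let $(N_\alpha)$ be the normaliser tower of a subgroup $H$ of $P$. Given $Y_0\leq Y$, define
\[Y_{\alpha+1}=\{y\in Y\mid (g-1)y\in Y_\alpha\hbox{ for all }g\in N_\alpha\},\]
with unions at limit ordinals. If each $Y_\alpha$ is invariant under $N_{\alpha+1}$, then the normaliser tower of $Y_0\rtimes H$ in $Y\rtimes P$ is $(Y_\alpha\rtimes N_\alpha)$.
\end{lemma}

\begin{pf}
The normaliser of $Y_\alpha\rtimes N_\alpha$ contains $N_{\alpha+1}$, and its image in $P$ lies in $N_{\alpha+1}$. It is therefore the product of $N_{\alpha+1}$ and its intersection with $Y$. This intersection consists of those $y$ whose commutators with $N_\alpha$ lie in $Y_\alpha$, so it is $Y_{\alpha+1}$. Limit stages are immediate.
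\end{pf}

This already yields uncountable heights if we use the following result of Thomas in place of Theorem~3.2 (see~\cite{Tho98,JST,KS12}). Let $P$ be a closed subgroup of the symmetric group on a set of infinite cardinality $\kappa$, that is, the automorphism group of a structure on that set with at most $\kappa$ relations. If $H\leq P$ and $|H|\leq\kappa$, then some centreless group of cardinality $\kappa$ has an automorphism tower of height $\nu(H,P)$. The group is $PGL_2(K)\rtimes H$, where $K$ is a field with automorphism group $P$, as constructed by Fried and Koll\'ar~\cite{FK}. We use this result only in the next theorem.

\begin{thm}
For each infinite cardinal $\kappa$ there is a centreless group $G$ of cardinality $\kappa$ with $\tau(G)=\kappa^+$.
\end{thm}

\begin{pf}
Let $T$ be the tree of finite sequences of elements of $\kappa$ in which consecutive terms are distinct, and let $Y$ be the group of all functions $T\to\F_2$. For $i\in\kappa$ put $(\partial_if)(w)=f(iw)$ if $iw\in T$, and $(\partial_if)(w)=0$ otherwise. Then $\partial_i^2=0$, so the operators $1+\partial_i$ generate a group $H$ of at most $\kappa$ automorphisms of $Y$. By Lemma~4.1 the tower of $H$ in $Y\rtimes H$ is $(Y_\alpha\rtimes H)$, where $Y_0=0$ and
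\[Y_{\alpha+1}=\{f\mid\partial_if\in Y_\alpha\hbox{ for all }i\}.\]

Let $T(f)$ be the tree of initial segments of sequences in the support of $f$. We have $T(\partial_if)=\{w\mid iw\in T(f)\}$. By induction, $f\in Y_\alpha$ if and only if $T(f)$ is well-founded and all its nodes have rank less than $\alpha$. The root of a well-founded subtree of $T$ has rank less than $\kappa^+$. Each $\alpha<\kappa^+$ occurs as such a rank: transport the tree of decreasing sequences of ordinals below $\alpha$ along an injection $\alpha\to\kappa$. Hence $\nu(H,Y\rtimes H)=\kappa^+$.

Finally, $Y\rtimes H$ acts faithfully on $H\times T\times\F_2$, with $H$ acting by left multiplication on the first entry, and with $f\in Y$ sending $(h,w,c)$ to $(h,w,c+(h^{-1}f)(w))$. The compact group $Y$ acts continuously, so each coset $hY$ is closed in the symmetric group. These cosets are distinguished by the image of a single point, so their union is closed, and Thomas's result applies.
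\end{pf}

For $\kappa=\aleph_0$ this tower stops at $\omega_1$ because only countably many operators act on $Y$. To go further we let a countable group grow, in finitely many steps, into a complicated uncountable group of operators, and only then allow it to act.

\section{Projective sets as stages of towers}

Let $\CC=\{0,1\}^\omega$ be the Cantor space, and for $d\geq1$ let $\pi:\CC^{d+1}\to\CC^d$ delete the last entry. The $\boldsymbol\Pi^1_1$ subsets of $\CC^d$ are the sets $\CC^d\setminus\pi(X)$ with $X$ a $G_\delta$ set, and the $\boldsymbol\Pi^1_{j+1}$ sets are those with $X$ a $\boldsymbol\Pi^1_j$ set. A set is {\sl projective\/} if it is $\boldsymbol\Pi^1_j$ for some $j$. See~\cite{Kec} for the basic properties of these classes.

A {\sl node\/} of level $n\geq1$ is an element $s$ of $T^d_n=(\{0,1\}^n)^d$. We write $[s]$ for the set of points of $\CC^d$ extending $s$, and $x|n$ for the node of level $n$ which $x$ extends. Nodes $s_i$ {\sl converge\/} to $x$ if, for each $n$, almost all of them extend $x|n$. Every infinite set of nodes contains a convergent sequence.

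For a finite field $k$, let $A^d_k$ be the reduced product of the rings $k^{T^d_n}$. It consists of the $k$-valued functions on the nodes, modulo those of finite support, and it has no non-zero nilpotent elements. The {\sl limit set\/} $\Lambda(f)\subseteq\CC^d$ of $f\in A^d_k$ is the set of limits of sequences of nodes in the support of $f$. It is compact, and is empty only if $f=0$. Since
\[\Lambda(f+g)\subseteq\Lambda(f)\cup\Lambda(g)\quad{\rm and}\quad\Lambda(fg)\subseteq\Lambda(f)\cap\Lambda(g),\]
each subset $X$ of $\CC^d$ determines an ideal
\[A^d_k(X)=\{f\in A^d_k\mid\Lambda(f)\subseteq X\}.\]

We say that $X\subseteq\CC^d$ is {\sl attainable\/} if, for each odd prime $q$, there are an odd product $P$, a countable subgroup $H$ with normaliser tower $(N_\alpha)$, a coordinatewise homomorphism $\theta$ from $P$ to the additive group of $A^d_{\F_q}$, and an integer $m\geq1$, such that
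\begin{equation}
\theta(N_\alpha)=0\ \hbox{ for }\alpha<m,\qquad\theta(N_\alpha)=A^d_{\F_q}(X)\ \hbox{ for }\alpha\geq m.
\end{equation}

In the next two proofs $q$ is a given odd prime. We choose an odd prime $p\neq q$, and a finite field $k$ of characteristic $q$ containing an element $\zeta$ of multiplicative order $p$. We abbreviate $A^d_k$ to $A$. The trace $\Tr:k\to\F_q$, applied at each node, maps $A(X)$ onto $A^d_{\F_q}(X)$.

\begin{lemma}
Every closed set $F\subseteq\CC^d$ is attainable.
\end{lemma}

\begin{pf}
For each node $s$ with $[s]\cap F=\emptyset$, let $c_s\in A$ be the characteristic function of the set of nodes extending $s$. Let $E$ be the ideal generated by these elements. We have $fc_s=0$ if and only if $\Lambda(f)\cap[s]=\emptyset$, so the annihilator of $E$ is $A(F)$.

Let $Z\leq A^\times$ consist of the functions with values in $\langle\zeta\rangle$. For $r\in A$ and $z\in Z$, define automorphisms of $W=A\oplus A$ by
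\[u_r(e,b)=(e,b+re)\quad{\rm and}\quad z(e,b)=(e,zb).\]
They generate an odd product $L=\{u_r\mid r\in A\}\rtimes Z$. Let $H$ be the countable subgroup generated by the constant function $\zeta$ and the elements $u_{c_s}$, and let $(L_\alpha)$ be its normaliser tower in $L$.

The subgroup $L^*=\{u_r\mid r\in E\}\rtimes Z$ contains $H$. Conjugation by $u_rz$ sends $\zeta$ to $u_{(1-\zeta)r}\zeta$, and this lies in $L^*$ only if $r\in E$. By induction, $L_\alpha\leq L^*$ for all $\alpha$. Both $H$ and $L^*$ have $A(F)\oplus0$ as their set of fixed points in $W$, so each $L_\alpha$ does too.

Apply Lemma~4.1 to $W\rtimes L$, with $W_0=0$. Since $(g-1)W\subseteq0\oplus A$ for all $g\in L$, we see inductively that $W_{\alpha+1}$ is the set of fixed points of $L_\alpha$. Thus $W_\alpha=A(F)\oplus0$ for all $\alpha\geq1$, and the invariance hypothesis holds. Since $L$ does not change the first entry, $\theta((e,b)g)=\Tr e$ defines a homomorphism on $W\rtimes L$. It satisfies~(2) with $m=1$.
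\end{pf}

\begin{lemma}
If $X_1,X_2\subseteq\CC^{d+1}$ are attainable, then so is $X=\CC^d\setminus\pi(X_1\cup X_2)$.
\end{lemma}

\begin{pf}
Choose data $(P^{(i)},H^{(i)},\theta_i,m_i)$ satisfying~(2) for $X_i$ and the prime $p$. Let $P=P^{(1)}\times P^{(2)}$, let $(N_\alpha)$ be the tower of $H=H^{(1)}\times H^{(2)}$, and let $m=\max\{m_1,m_2\}$. Define an additive map $\pi_*:A^{d+1}_{\F_p}\to A^d_{\F_p}$ by $(\pi_*f)(s)=\sum_{s'}f(s,s')$, where $s'$ ranges over $\{0,1\}^n$ if $s$ has level $n$. Then
\[\chi(g_1,g_2)=\zeta^{\pi_*(\theta_1(g_1)+\theta_2(g_2))}\]
defines a coordinatewise homomorphism $\chi:P\to A^\times$ with $\chi(H)=1$. The ideals
\[I_\alpha=\{a\in A\mid(\chi(g)-1)a=0\hbox{ for all }g\in N_\alpha\}\]
decrease from $I_0=A$, and we first show that
\begin{equation}
I_\alpha=A(X)\quad\hbox{for all }\alpha\geq m.
\end{equation}

For such $\alpha$, the group $\chi(N_\alpha)$ is generated by the elements $\zeta^{\pi_*f}$ with $\Lambda(f)$ contained in $X_1$ or in $X_2$. The function $\zeta^{\pi_*f}-1$ has the same support as $\pi_*f$. By compactness its limit set lies in $\pi(\Lambda(f))$, which is disjoint from $X$, so it annihilates $A(X)$. Conversely, suppose that $a\notin A(X)$. Then there are $x\in\Lambda(a)$ and $x'\in\CC$ with $(x,x')\in X_1\cup X_2$. Choose nodes $s_j$ in the support of $a$, of distinct levels $n_j$, converging to $x$, and let $f$ be the characteristic function of the nodes $(s_j,x'|n_j)$. Then $\Lambda(f)=\{(x,x')\}$, while $(\zeta^{\pi_*f}-1)a$ is non-zero at every $s_j$. Hence $a\notin I_\alpha$, proving~(3).

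We now introduce a nilpotent variable, whose purpose is to cause a delay until the ideals $I_\alpha$ have stopped decreasing. Let $S=A[t]/(t^{m+1})$ and $W=S\oplus S$. The group $J=1+tS$ acts on $W$ by multiplication, while $U=\{u_r\mid r\in A\}$ and $P$ act by
\[u_r(e,b)=(e,b+re)\quad{\rm and}\quad g(e,b)=(e,\chi(g)b).\]
This gives a coordinatewise action of the odd product $L=(J\times U)\rtimes P$, in which $J$ is central and $gu_rg^{-1}=u_{\chi(g)r}$. Let $(L_\alpha)$ be the tower of the countable subgroup $L_0=\langle1+t\rangle\times H$ in $L$. Since $H$ centralises $J\times U$, Lemma~4.1 gives $L_\alpha=(J\times U)\rtimes N_\alpha$ for all $\alpha\geq1$.

Next we apply Lemma~4.1 to the odd product $W\rtimes L$, with $W_0=0$. For $0\leq j\leq m$ put
\[B_j=I_0t^m+I_1t^{m-1}+\cdots+I_jt^{m-j}.\]
These are ideals of $S$, with $tB_0=0$ and $tB_j\subseteq B_{j-1}\subseteq B_j$. We claim that
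\begin{equation}
W_1=B_0\oplus B_0,\quad W_{j+1}=B_{j-1}\oplus B_j\ \ (1\leq j\leq m),\quad W_\alpha=B_m\oplus B_m\ \ (\alpha\geq m+2).
\end{equation}
All these subgroups are $L$-invariant, as the lemma requires.

The first formula holds because $W_1$ is the kernel of multiplication by $t$. Suppose that $\alpha\geq1$ and that $W_\alpha=B'\oplus B$ is as in~(4), so that $tB\subseteq B'$. Then $(e,b)\in W_{\alpha+1}$ if and only if
\[te\in B',\quad e\in B,\quad tb\in B,\quad{\rm and}\quad(\chi(g)-1)b\in B\ \hbox{ for all }g\in N_\alpha.\]
The first two conditions just say that $e\in B$. For the other two, write $b=\sum_{i=0}^mb_it^{m-i}$. Note that if $(\chi(g)-1)b_i\in I_i$ for all $g\in N_i$, then $(\chi(g)-1)^2b_i=0$ for all these $g$, and so $b_i\in I_i$, since $A$ has no non-zero nilpotent elements.

If $\alpha=j\leq m$ then $B=B_{j-1}$. The third condition gives $b_i=0$ for $i>j$. The fourth gives $b_j\in I_j$ and, by the remark just made, $b_i\in I_i$ for $i<j$. Thus $b\in B_j$, and conversely each element of $B_j$ satisfies both conditions. If $\alpha>m$ then $B=B_m$, and the same remark shows that the conditions hold if and only if $b\in B_m$. This proves~(4).

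Finally, $L$ does not change the constant term of $e$, so the trace of this term defines a coordinatewise homomorphism $W\rtimes L\to A^d_{\F_q}$. By~(3) and~(4) it vanishes on $W_\alpha\rtimes L_\alpha$ for $\alpha<m+2$, and it maps each later stage onto $\Tr I_m=A^d_{\F_q}(X)$.
\end{pf}

\begin{thm}
Every projective subset of $\CC^d$ is attainable.
\end{thm}

\begin{pf}
We treat all $d$ simultaneously. Closed sets are attainable by Lemma~5.1. Applying Lemma~5.2 to $X_1=X_2=F\times\CC$, with $F$ closed, shows that open sets are attainable. Applying it to one closed and one open cylinder shows that the intersection of an open set and a closed set is attainable.

If $F_0,F_1,\ldots$ are closed, then their union is the projection of the set of pairs $(x,x')$ such that, for some $j$, $x\in F_j$ and $x'$ begins with $0^j1$. This set is closed in the open set where $x'\neq000\ldots$, so it is attainable. By Lemma~5.2, every $G_\delta$ set is therefore attainable. The same lemma now gives all $\boldsymbol\Pi^1_j$ sets, by induction on $j$.
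\end{pf}

\section{Towers of large height}

Let $\prec$ be a binary relation on $\CC$. A point $x$ is {\sl well-founded\/} if there is no infinite sequence $x\succ x_1\succ x_2\succ\cdots$, and it then has an ordinal rank
\[\rho(x)=\sup\{\rho(x')+1\mid x'\prec x\}.\]
If all points are well-founded, the relation is well-founded and its rank is $\sup_x(\rho(x)+1)$.

\begin{prop}
For each projective relation $\prec$ on $\CC$ there is a countable subgroup of an odd product whose normaliser tower has height greater than $\rho(x)$ for every well-founded point $x$.
\end{prop}

\begin{pf}
The space $(\omega+1)\times\CC^\omega$ is homeomorphic to $\CC$, and we identify the two. Its subset
\[X=\{(j;x_0,x_1,\ldots)\mid j<\omega\hbox{ and }x_0\succ x_1\succ\cdots\succ x_j\}\]
is projective. Call two points $(j;x_0,x_1,\ldots)$ and $(j';x'_0,x'_1,\ldots)$ {\sl compatible\/} if either one of $j,j'$ is $\omega$, or else $j\neq j'$ and $x_i=x'_i$ for all $i\leq\min\{j,j'\}$. This relation is closed and symmetric. The terms of an infinite sequence of pairwise compatible points of $X$ have distinct entries $j$, so they determine an infinite descending sequence for $\prec$, starting at their common entry $x_0$.

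Call nodes $s,s'\in T^1_n$ compatible if some point of $[s]$ is compatible with some point of $[s']$. Let $Q_n$ be the commutative $\F_3$-algebra with generators $z_s$ ($s\in T^1_n$), subject to $z_s^2=0$ for all $s$, and to $z_sz_{s'}=0$ for incompatible $s$ and $s'$. It has a basis consisting of the monomials on sets of distinct, pairwise compatible nodes. Let $Q$ be the reduced product of these rings. The formula
\[\epsilon(f)=\Bigl(\,\prod_{s\in T^1_n}(1+f(s)z_s)\Bigr)_n\]
defines a coordinatewise homomorphism from the additive group of $A^1_{\F_3}$ to $Q^\times$. For $y\in\CC$, let $f_y$ be the characteristic function of the nodes $y|n$. Then $\Lambda(f_y)=\{y\}$, and $\epsilon(f_y)-1$ is the element $z_y=(z_{y|n})_n$. Define an increasing sequence of ideals of $Q$ by $Z_0=0$ and
\[Z_{\alpha+1}=\{c\in Q\mid(\epsilon(f)-1)c\in Z_\alpha\hbox{ for all }f\in A^1_{\F_3}(X)\},\]
with unions at limit ordinals, and let $Z_\infty$ be its eventual value.

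Given a descending sequence $x_0\succ\cdots\succ x_r$ of well-founded points, put
\[y_j=(j;x_0,\ldots,x_j,x_j,x_j,\ldots)\quad{\rm and}\quad c(x_0,\ldots,x_r)=z_{y_0}\cdots z_{y_r}.\]
The points $y_j$ lie in $X$ and are distinct and pairwise compatible, so this product is non-zero. We show by induction on $\alpha$ that it lies outside $Z_\alpha$ whenever $\rho(x_r)\geq\alpha$. This is clear for $\alpha=0$ and at limit ordinals. If $\rho(x_r)\geq\alpha+1$, choose $x_{r+1}\prec x_r$ with $\rho(x_{r+1})\geq\alpha$. Then $z_{y_{r+1}}c(x_0,\ldots,x_r)\notin Z_\alpha$, so $c(x_0,\ldots,x_r)\notin Z_{\alpha+1}$. In particular, $c(x)\notin Z_{\rho(x)}$ for each well-founded point $x$.

On the other hand $c(x)\in Z_\infty$. Suppose not, and put $y=(0;x,x,\ldots)$ and $f_0=f_y$. We can then choose $f_1,f_2,\ldots\in A^1_{\F_3}(X)$ successively so that no product $\prod_{i=0}^r(\epsilon(f_i)-1)$ lies in $Z_\infty$. Each of these products is non-zero in infinitely many coordinates. Every monomial in $\epsilon(f_i)-1$ involves a node in the support of $f_i$, so in each such coordinate there are pairwise compatible nodes $s_0,\ldots,s_r$, with $s_i$ in the support of $f_i$. Since compatibility is closed, passing to convergent subsequences gives pairwise compatible points in $\Lambda(f_0),\ldots,\Lambda(f_r)$. This holds for every $r$, so by the compactness of $\prod_i\Lambda(f_i)$ we can choose pairwise compatible points in all the sets $\Lambda(f_i)$ at once. They lie in $X$, and the first is $y$. This contradicts the well-foundedness of $x$. We have therefore shown that
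\begin{equation}
Z_{\rho(x)+1}\neq Z_{\rho(x)}\quad\hbox{for every well-founded point $x$}.
\end{equation}

It remains to turn $(Z_\alpha)$ into a normaliser tower. By Theorem~5.3 there are data $(P,H,\theta,m)$ satisfying~(2) for $X$ and the prime $3$. Let $S=Q[t]/(t^{m+1})$ and $J=1+tS$. Let $L=J\times P$ act on $S$, with $J$ acting by multiplication and $g\in P$ acting as multiplication by $\epsilon(\theta(g))$. Then $S\rtimes L$ is an odd product. The tower of the countable subgroup $L_0=\langle1+t\rangle\times H$ in $L$ is given by $L_\alpha=J\times N_\alpha$ for $\alpha\geq1$.

Apply Lemma~4.1 with $S_0=0$. The resulting subgroups $S_\alpha$ are ideals, so they are $L$-invariant. Since $N_j$ acts trivially for $j<m$, we have $S_j=t^{m+1-j}S$ for $j\leq m$, and in particular $S_m=tS$. The group $J$ acts trivially on $S/tS=Q$, and $\theta(N_\alpha)=A^1_{\F_3}(X)$ for all $\alpha\geq m$, so $S_{m+\alpha}/tS=Z_\alpha$ for all $\alpha$. By~(5), $\nu(L_0,S\rtimes L)>m+\rho(x)\geq\rho(x)$.
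\end{pf}

\begin{thm}
There is a countable, residually finite, centreless group $G$ such that $\tau(G)$ is greater than the rank of every projective well-founded relation on $\CC$. In particular, $\tau(G)>\omega_1$.
\end{thm}

\begin{pf}
For each $j\geq1$ there is a universal $\boldsymbol\Pi^1_j$ set $\mathcal U_j\subseteq\CC\times\CC^2$, whose sections include all the $\boldsymbol\Pi^1_j$ subsets of $\CC^2$~\cite[\S37]{Kec}. Define a projective relation on $\CC^2\cong\CC$ by putting $(a,x)\prec_j(a',x')$ if $a=a'$ and $(a,x,x')\in\mathcal U_j$. Let $H^{(j)}\leq P^{(j)}$ be the groups which Proposition~6.1 gives for $\prec_j$.

Let $P$ be the reduced product of all the finite factors $P^{(j)}_n$, indexed by the pairs $(j,n)$. It contains each $P^{(j)}$ as a direct factor. Let $H$ be the countable subgroup generated by the groups $H^{(j)}$. For each $j$ we have $P=P^{(j)}\times P'$ and $H=H^{(j)}\times H'$ with $H'\leq P'$, so $\nu(H,P)\geq\nu(H^{(j)},P^{(j)})$. Theorem~3.2 gives a countable, residually finite, centreless group $G$ with $\tau(G)=\nu(H,P)$.

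Now take any projective well-founded relation, of rank $\beta$. Copy it onto one half of $\CC$, and place a point of the other half above it. The resulting relation is $\boldsymbol\Pi^1_j$ for some $j$ and has a point of rank $\beta$. Hence $\prec_j$ has a well-founded point of rank $\beta$, and $\tau(G)>\beta$. Finally, the codes for well-orderings of subsets of $\omega$, compared by order type, give a projective well-founded relation of rank $\omega_1$.
\end{pf}

\begin{cor}
If the continuum hypothesis holds, or if $\CC$ has a projective well-ordering, then the group $G$ in Theorem~6.2 satisfies $2^{\aleph_0}<\tau(G)<(2^{\aleph_0})^+$.
\end{cor}

\begin{pf}
In either case there is a projective well-founded relation of rank at least $2^{\aleph_0}$. The upper bound is Thomas's theorem.
\end{pf}

\noindent{\bf Example 6A.} Harrington~\cite{Har} constructed models of ZFC in which the continuum is large and has a projective well-ordering. By Corollary~6.3, in such a model the tower of a countable group can have more than $2^{\aleph_0}$ as its height. This is the counterpart, for $\kappa=\aleph_0$, of the consistency result in~\cite{JST}. Since $\tau_{\aleph_0}<2^{\aleph_0}$ is also consistent~\cite{Tho98,JST}, ZFC does not decide which of these two ordinals is the greater.

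\medskip

\noindent{\bf Example 6B.} Woodin~\cite{Woo} showed that Martin's Maximum implies $\boldsymbol\delta^1_2=\omega_2$. Under this axiom, Theorem~6.2 therefore gives a countable group with $\tau(G)>\omega_2$.

\medskip

We have not determined $\tau_{\aleph_0}$ exactly: a gap remains between the lower bound in Theorem~6.2 and the upper bound in~\cite{KS09}. Each set in \S5 is obtained from finitely many applications of Lemma~5.2, and it would be interesting to know how far a transfinite iteration could narrow this gap.

\begin{thebibliography}{99}

\bibitem{BS} R. P. Bryant and D. Singerman, Foundations of the theory of maps on surfaces with boundary, {\sl Quart. J. Math. Oxford} 36 (1985), 17--41.

\bibitem{CM} R. Cori and A. Mach\`\i, Construction of maps with prescribed automorphism group, {\sl Theoret. Comput. Sci.} 21 (1982), 91--98.

\bibitem{FK} E. Fried and J. Koll\'ar, Automorphism groups of fields, in {\sl Universal Algebra (Esztergom, 1977)}, Colloq. Math. Soc. J\'anos Bolyai 29, 1982, 293--303.

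\bibitem{Ham} J. D. Hamkins, How tall is the automorphism tower of a group?, in {\sl Logic and Algebra}, Contemp. Math. 302, 2002, 49--57.

\bibitem{Har} L. Harrington, Long projective wellorderings, {\sl Ann. Math. Logic} 12 (1977), 1--24.

\bibitem{JP} G. A. Jones and A. Poulton, Maps admitting trialities but not dualities, {\sl European J. Combin.} 31 (2010), 1805--1818.

\bibitem{JT} G. A. Jones and J. S. Thornton, Operations on maps, and outer automorphisms, {\sl J. Combin. Theory Ser. B} 35 (1983), 93--103.

\bibitem{JST} W. Just, S. Shelah and S. Thomas, The automorphism tower problem revisited, {\sl Adv. Math.} 148 (1999), 243--265.

\bibitem{KS09} I. Kaplan and S. Shelah, The automorphism tower of a centerless group without Choice, {\sl Arch. Math. Logic} 48 (2009), 799--815.

\bibitem{KS12} I. Kaplan and S. Shelah, Automorphism towers and automorphism groups of fields without Choice, in {\sl Groups and Model Theory}, Contemp. Math. 576, 2012, 187--203.

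\bibitem{Kec} A. S. Kechris, {\sl Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{Neu} B. H. Neumann, Some remarks on infinite groups, {\sl J. London Math. Soc.} 12 (1937), 120--127.

\bibitem{PR} G. Paolini and J.-L. Rabideau, Realizing non-Archimedean Polish groups as outer automorphism groups, arXiv:2605.24772.

\bibitem{She} S. Shelah, The height of the automorphism tower of a group, preprint, no.~810 in the author's list of publications.

\bibitem{Tho85} S. Thomas, The automorphism tower problem, {\sl Proc. Amer. Math. Soc.} 95 (1985), 166--168.

\bibitem{Tho98} S. Thomas, The automorphism tower problem II, {\sl Israel J. Math.} 103 (1998), 93--109.

\bibitem{Wie} H. Wielandt, Eine Verallgemeinerung der invarianten Untergruppen, {\sl Math. Z.} 45 (1939), 209--244.

\bibitem{Wil} S. E. Wilson, Operators over regular maps, {\sl Pacific J. Math.} 81 (1979), 559--568.

\bibitem{Woo} W. H. Woodin, {\sl The Axiom of Determinacy, Forcing Axioms, and the Nonstationary Ideal}, de Gruyter, 1999.

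\end{thebibliography}
\end{document}
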